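\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\p}{\partial}
\newcommand{\ti}{\widetilde}
\newcommand{\ula}{{\underline\lambda}}
\newcommand{\umu}{{\underline\mu}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title{Uniqueness of threshold two-bubble wave maps\\ in low equivariance classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider equivariant wave maps $\R^{1+2}\to\mathbb S^2$ of degree zero whose energy is twice that of the harmonic map. In the corotational class we prove that, up to symmetries, exactly one such map fails to scatter. Thus the minimal blow-up solution constructed by Rodriguez is unique. We also show that it concentrates at the scale $t^2/(|\log t|+\log|\log t|+O(1))$. The same method gives uniqueness in the equivariance classes $k=2,3$. Together with the theorem of Jendrej and Lawrie for $k\ge4$, this settles uniqueness at the threshold in every class. The proof takes place in the energy space. It uses a local energy decay estimate, obtained by removing the zero mode of the linearized operator with a transformation that loses no derivatives.
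\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wave maps}
Let $k\ge1$ be an integer. A map $\R^{1+2}\to\mathbb S^2$ of the form $(\sin\psi\cos k\theta,\sin\psi\sin k\theta,\cos\psi)$, with $\psi=\psi(t,r)$, is a wave map when
\begin{equation}\label{wm}
\p_t^2\psi-\p_r^2\psi-\frac1r\p_r\psi+\frac{f(\psi)}{r^2}=0,\qquad f(\psi):=\frac{k^2}2\sin2\psi .
\end{equation}
The case $k=1$ is called corotational. We write $\vec\psi=(\psi,\p_t\psi)$. The energy
\[
\E(\vec\psi)=\pi\int_0^\infty\Big((\p_t\psi)^2+(\p_r\psi)^2+k^2\frac{\sin^2\psi}{r^2}\Big)r\,dr
\]
is conserved. Both the equation and the energy are invariant under
\begin{equation}\label{sym}
\psi(t,r)\mapsto\pm\psi\Big(\pm\frac{t-t_0}{\mu},\frac r\mu\Big),\qquad t_0\in\R,\ \mu>0,
\end{equation}
where the two signs are independent. We work with maps of degree zero, that is, in the space
\[
\HH=H\times L^2,\qquad L^2=L^2(r\,dr),\qquad \|v\|_H^2=\|\p_rv\|_{L^2}^2+\|v/r\|_{L^2}^2 .
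\]
Data in $\HH$ generate a unique maximal solution that is continuous in $\HH$ and has $r^{-2}\psi^3\in L^1_tL^2$ on compact time intervals; see \cite{CKLS,JL1}. A solution \emph{scatters} in a time direction if it is global in that direction and approaches in $\HH$ a solution of the linearization of \eqref{wm} at $0$.

The harmonic map $Q(r)=2\arctan r^k$ and its rescalings $Q_\la=Q(\cdot/\la)$ are static solutions of energy $4\pi k$. A solution in $\HH$ of energy $8\pi k$ is called a \emph{threshold solution}.

\subsection{History and motivation}
Solutions in $\HH$ of energy less than $8\pi k$ scatter in both directions \cite{CKLS}. The threshold dynamics were described by Jendrej and Lawrie for $k\ge2$, and by Rodriguez for $k=1$.

\begin{thm}[{\cite{JL1,R}}]\label{t:known}
Let $\vec\psi$ be a threshold solution that fails to scatter in at least one time direction. After a symmetry \eqref{sym}, its interval of existence is $(T_-,\infty)$, where $T_-=0$ if $k=1$ and $T_-=-\infty$ if $k\ge2$, it scatters as $t\to\infty$, and
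\begin{equation}\label{twob}
\lim_{t\to T_-}\|\vec\psi(t)-(Q_{\la(t)}-Q,0)\|_\HH=0 .
\end{equation}
Here $\la$ is continuous and, near $T_-$,
\begin{equation}\label{rates}
\la\sim\frac{t^2}{|\log t|}\quad(k=1),\qquad e^{-C|t|}\le\la\le e^{-|t|/C}\quad(k=2),\qquad\la\sim|t|^{-\frac2{k-2}}\quad(k\ge3).
\end{equation}
\end{thm}

The symbol $\sim$ denotes comparability up to constants. We call a solution with these properties a \emph{normalized two-bubble}. One was constructed for $k=1$ in \cite{R}, and for $k\ge3$ by Jendrej \cite{J}. The construction in \cite{J} is understood to apply to $k=2$ as well; see \cite[Section 1]{HK}. Theorem \ref{t:known} does not say how many such solutions there are. For large $k$ this is known.

\begin{thm}[{\cite{JL3}}]\label{t:JL}
If $k\ge4$, any two normalized two-bubbles differ by a time translation.
\end{thm}

The proof compares an arbitrary two-bubble with a special one, whose higher regularity and refined expansion are established in \cite{JL2}. That construction uses the decay of $r\p_rQ$. Jendrej and Lawrie state in \cite{JL3} that they expect uniqueness for $k=1,2,3$. They describe the obstruction as technical for $k=3$ and more delicate for $k=2$, and for $k=1$ they refer to \cite[Conjecture 1.9]{JLR}. The corotational case differs from the others in two ways: $r\p_rQ\notin L^2$, and the solution blows up in finite time.

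Soliton resolution for \eqref{wm} is now known at all energies \cite{DKMM,JL4}, and further multi-bubble solutions have been constructed for $k\ge2$ \cite{JK,KP,HK}. For $k=1$, the paper \cite{JLR} determines the leading order of the blow-up rate for certain radiation fields that vanish to high order at the origin. In \eqref{twob} the role of the radiation is played by $-Q$, which vanishes only to first order.

\subsection{Main results}
Our first result treats all the classes left open by Theorem \ref{t:JL}.

\begin{thm}[Main Theorem 1]\label{t:main}
If $k=1$, any two normalized two-bubbles coincide. If $k=2$ or $k=3$, any two normalized two-bubbles differ by a time translation.
\end{thm}

We assume no regularity or decay beyond finite energy. Let $\psi_c$ denote the corotational solution constructed in \cite{R}. The three theorems above, with \cite{CKLS}, give the following classification.

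\begin{cor}
For every $k\ge1$, any two threshold solutions that fail to scatter in some time direction are related by a symmetry \eqref{sym}. In particular, a corotational solution in $\HH$ with $\E\le8\pi$ either scatters in both directions or equals $\pm\psi_c(\pm(t-t_0)/\mu,r/\mu)$ for some $t_0\in\R$ and $\mu>0$.
\end{cor}

For $k=1$ this is an analogue of the uniqueness of minimal mass blow-up for the nonlinear Schr\"odinger equation \cite{Me,RaSz}. Our second result replaces the two-sided bound in \eqref{rates} by an expansion.

\begin{thm}[Main Theorem 2]\label{t:rate}
Let $k=1$. For small $t>0$ we have $\psi_c(t,r)=\pi-Q(r)$ when $r\ge t$, and there is a scale
\[
\la(t)=\frac{t^2}{|\log t|+\log|\log t|+O(1)}
\]
such that
\[
\|\psi_c(t)-Q_{\la(t)}+Q\|_H\lesssim\frac t{|\log t|},\qquad\|\p_t\psi_c(t)\|_{L^2}^2=16\la(t)\big(1+O(|\log t|^{-1})\big).
\]
\end{thm}

\subsection{Outline}
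We compare two arbitrary two-bubbles directly. Write each as $Q_\la-Q_\mu+g$. When the two equations for $g$ are subtracted, the potentials leave an error of size $\la^{-3}(\ti\la-\la)g$ near $r=\la$. The available bounds on $\|g\|_H$ are too weak to treat this term by an energy estimate. It becomes perturbative once $g$ satisfies a local energy decay estimate.

The zero mode $r\p_rQ$ obstructs such an estimate. In Section 2 we remove it with the double commutation transformation of spectral theory \cite{AM,GT}. This is an operator of order zero, and it applies equally to a resonance and to an eigenfunction. We prove that the transformed potential is repulsive, so that a standard Morawetz multiplier applies.

The idea of conjugating to a repulsive operator and then using a Morawetz or virial identity is not new. With first order factorizations it was used for wave maps by Rodnianski and Sterbenz \cite{RS}, for multi-bubbles with $k\ge2$ at higher regularity by Hwang and Kim \cite{HK}, and for Klein--Gordon equations in \cite{KMM}. The order zero transformation lets us stay in the energy space and include $k=1$.

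Section 3 derives the transformed equations. Section 4 shows that the transformed remainder is smaller than energy conservation alone guarantees, and proves Theorem \ref{t:rate}. Section 5 proves Theorem \ref{t:main} by a contraction estimate.

\section{Preliminaries}

From now on $k\in\{1,2,3\}$. We set $\iota=0$ if $k=1$ and $\iota=1$ otherwise. We use the notation
\[
\ang{v,w}=\int_0^\infty vw\,r\,dr,\quad v_\la=v(\cdot/\la),\quad v_\ula=\la^{-1}v_\la,\quad\La=r\p_r,\quad\La_0=1+\La ,
\]
and the embedding $\|v\|_{L^\infty}\lesssim\|v\|_H$. In a pair $\vec v=(v,\dot v)$ the dot is only a label. Put
\[
\phi=\La Q=k\sin Q=\frac{2kr^k}{1+r^{2k}},\qquad L_0=-\p_r^2-\frac1r\p_r+\frac{k^2}{r^2},\qquad V^\la=-\frac{2\phi_\la^2}{r^2},\qquad V=V^1 .
\]
The linearized operator at $Q$ is $L=L_0+V$, and $L\phi=0$. Fix $Z\in C_c^\infty(1,2)$ with $\ang{Z,\phi}=1$. We have $\ang{Lv,v}=\|\phi\,\p_r(v/\phi)\|_{L^2}^2$, and $V$ defines a compact form on $H$. This gives the standard coercivity estimate
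\begin{equation}\label{coer}
\|v\|_H^2\lesssim\ang{Lv,v}+\ang{Z,v}^2 .
\end{equation}

\subsection{Removing the zero mode}
Define
\[
I(r)=\int_0^r\phi^2s\,ds,\qquad y=r\phi,\qquad z=y/I,\qquad c=k\cos Q,\qquad n=yz .
\]
Then $\La I=y^2=nI$, and
\begin{equation}\label{odes}
\La y=(1+c)y,\quad\La z=(1+c-n)z,\quad\La c=c^2-k^2=-\phi^2,\quad\La n=n(2+2c-n).
\end{equation}
Near $r=0$ the functions $r^{-k-1}y$, $r^{k+1}z$, $c$ and $n$ are positive and analytic in $r^{2k}$, with $c(0)=k$ and $n(0)=2k+2$. We measure decay by the weight
\[
\om(r)=\begin{cases}r,&r\le1,\\(1+\log r)^{-1},&r\ge1,\ k=1,\\ r^{-1},&r\ge1,\ k=2,3.\end{cases}
\]
Note that $\om/r\in L^2$. For $r\ge1$ we have $y\lesssim1$ and $z\lesssim\om$. If $k\ge2$, then also $y\lesssim\om$. If $k=1$, then $1+c=2/(1+r^2)$, and $I=4\log r+O(1)$ for $r\ge1$.

The transformation is $U=1-K$, where
\[
Kv=\phi\,\alpha_v,\qquad\alpha_v(r)=\frac1{I(r)}\int_0^r\phi v\,s\,ds .
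\]
Clearly $U\phi=0$. We say that an operator $A$ has kernel $a$ if $Av(r)=r^{-1}\int_0^\infty a(r,s)v(s)\,ds$. Thus $K$ has kernel $z(r)y(s)\mathbf 1_{s<r}$. Define $A_\la$ by $A_\la v_\la=(Av)_\la$, and put $A'=\p_\la A_\la|_{\la=1}$. Their kernels are $a(r/\la,s/\la)$ and $-(r\p_r+s\p_s)a$, and $\la\p_\la A_\la=A'_\la$. Finally let $Mv(r)=r^{-1}\int_0^r|v|\,ds$. Hardy's inequality gives $\|r^{-\gamma}Mv\|_{L^2}\lesssim\|r^{-\gamma}v\|_{L^2}$ for $\gamma>0$.

\begin{lem}\label{l:U}
\emph{(a)} For $v\in L^2$ and $\rho>0$,
\begin{equation}\label{planch}
\int_0^\rho v^2r\,dr=\int_0^\rho(Uv)^2r\,dr+I(\rho)\alpha_v(\rho)^2 .
\end{equation}
Moreover $U^*U=1$ if $k=1$, while $U^*U$ is the orthogonal projection onto $\phi^\perp$ if $k\ge2$.

\emph{(b)} For $A=K$ and for $A=U'$,
\begin{equation}\label{Kpt}
|Av|+|\La Av|\lesssim\om(\max(1,r))\,(|v|+Mv).
\end{equation}
In particular $U$ is bounded on $H$, and if $k\ge2$ then
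\begin{equation}\label{Ksmall}
\|A_\la v\|_{L^2}\lesssim\la\|v/r\|_{L^2},\qquad\|A_\la v\|_H\lesssim\la\|v/r^2\|_{L^2}.
\end{equation}

\emph{(c)} There is an operator $R$ such that $v=Uv+RUv+\ang{Z,v}\phi$ for $v\in H$, and
\begin{equation}\label{Rpt}
|Rw(r)|+|\La Rw(r)|\lesssim|w(r)|+\int_0^\infty\min(1,x^{-2})|w(xr)|\,dx .
\end{equation}

\emph{(d)} With $\Gamma=U'U^*$,
\begin{equation}\label{Gam}
\|U'v\|_H+\|U''v\|_H\lesssim\|\om v/r\|_{L^2},\qquad\|\Gamma v\|_{L^2}+\|\Gamma'v\|_{L^2}\lesssim\int_0^\infty\om|v|\,dr .
\end{equation}

\emph{(e)} Let $X=-4U(r^{k-2}\phi^2)$ and $Y=-UZ$. Then $X,Y,\La_0X,\La_0Y$ are $O(\om/r)$. If $k\ge2$, so are $U'\phi$ and $\La_0U'\phi$. If $k=1$, then $|\La_0X|+|\La_0Y|\lesssim\om^2/r$.
\end{lem}

\begin{proof}
(a) Differentiation gives $\p_r\alpha_v=zUv$ and $\p_r(I\alpha_v^2)=r(v^2-(Uv)^2)$. Since $I(\rho)\alpha_v(\rho)^2\le\|v\|^2_{L^2(r<\rho)}$, integration yields \eqref{planch}. As $\rho\to\infty$, the last term of \eqref{planch} tends to $\ang{\phi,v}^2/\|\phi\|_{L^2}^2$ if $k\ge2$. If $k=1$ it tends to $0$, first for compactly supported $v$ and then by density.

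(b) On $s<r$ we have $z(r)y(s)\lesssim\om(\max(1,r))$. By \eqref{odes}, applying $r\p_r$ or $s\p_s$ preserves this bound. This proves \eqref{Kpt}, and the rest follows from Hardy's inequality.

(c) Put $R_0w=\phi\int_1^rzw\,ds$. From $\p_r\alpha_v=zUv$ we get $v=Uv+R_0Uv+\alpha_v(1)\phi$. So we may take $Rw=R_0w-\ang{Z,w+R_0w}\phi$. We have $y(r)z(s)\lesssim1$ for $1<s<r$, and $y(r)z(s)\lesssim(r/s)^2$ for $r<s<1$. Also $y\lesssim\min(1,r^2)$. Hence the kernel of $R$ is $O(\min(1,r^2/s^2))$. Finally, $\La Rw=cRw+nw$.

(d) The kernel of $U'$ is supported in $s<r$, where it equals
\[
\La z(r)y(s)+z(r)\La y(s)=z(r)y(s)\big[(1+c-n)(r)+(1+c)(s)\big].
\]
The bracket is bounded. It is $O(r^{2k})$ for $r\le1$, and it is $O(\om(r)+(1+s^2)^{-1})$ for $r\ge1$ if $k=1$. So the kernel is $O(\om(r)\om(s))$. The same holds for its derivatives by $r\p_r$ and $s\p_s$ in $s<r$. Hardy's inequality gives the first estimate.

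The kernel of $U'K^*$ is $z(s)[\La z(r)I(\rho)+\frac12z(r)y(\rho)^2]$, with $\rho=\min(r,s)$. Therefore $\Gamma$ has kernel
\[
z(r)e(s)\mathbf 1_{s<r}-e(r)z(s)\mathbf 1_{s>r},\qquad e:=(1+c-n/2)y .
\]
Both $e$ and $\La e$ are $O(r^{3k+1})$ for $r\le1$ and $O(\om)$ for $r\ge1$. Hence $\Gamma$ and $\Gamma'$ have kernels $O(\om(r)\om(s))$, which gives the second estimate.

(e) The claim for $U'\phi$ follows from the kernel bounds in (d). Each of $X,Y$ is $O(r)$ at the origin and equals a multiple of $z/r$ plus $O(r^{-3})$ at infinity. These remainder bounds persist under $\La$. It remains to note that $\La_0(z/r)=\La z/r$, and that $|\La z|\lesssim\om^2$ for $r\ge1$ if $k=1$.
\end{proof}

The next lemma is the reason for using $U$.

\begin{lem}\label{l:W}
We have $UL=(L_0+r^{-2}W)U$, where $W$ is bounded, positive and decreasing, and $|\La W|\lesssim\om^2$. If $k\ge2$, then $W\lesssim1/r$.
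\end{lem}

\begin{proof}
Let $\ti L=L-2(\log I)''$. Conjugation by $r^{1/2}$ turns $L$ into an operator $-\p_r^2+q$ and $K$ into $u\mapsto\zeta\int_0^rpu\,ds$. Here $p=r^{1/2}\phi$, $p''=qp$, $I'=p^2$ and $\zeta=p/I$. Differentiating twice gives $\ti L\zeta=0$. So for $u\in C_c^\infty(0,\infty)$,
\[
\ti LKu-KLu=-2\zeta'pu-\zeta(pu)'-\zeta(p'u-pu')=-2(\zeta p)'u=(\ti L-L)u .
\]
This says $\ti LU=UL$. The identity extends to $H$ in the sense of distributions, because $U^*$ maps $C_c^\infty(0,\infty)$ into $H$.

Put $m=n-c$. By \eqref{odes}, $\ti L=L_0+r^{-2}W$, where
\[
W=2m^2-2n-2k^2,\qquad\La m=2n+k^2-m^2,\qquad\La n=n(2+n-2m).
\]
As $r\to\infty$ we have $n\to0$, $m\to k$ and $W\to0$. Also $|\La c|+|\La n|\lesssim\om^2$. It therefore suffices to prove $\La W<0$.

We have $\La\big(I(2+2c-n)\big)=-2I\phi^2<0$. Integrating from $0$ gives $2m>n+2$ and $\La n<0$. Next,
\[
\La\big((I/\phi)^2\La m\big)=2(I/\phi)^2\La n<0,
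\]
so $\La m<0$. At a zero of $\La W$ we have $\La n=2m\La m$, and substitution gives
\[
\La^2W=4(\La m)^2\Big(1-\frac{2m^2}n\Big)+4\La m\,\big(2m^2-n(m-1)\big).
\]
Both terms are negative, since $0<n<2m$ and $m>1$. Near the origin, \eqref{odes} gives
\[
c=k-2kr^{2k}+O(r^{4k}),\qquad n=2k+2-\tfrac{4k(k+1)}{2k+1}r^{2k}+O(r^{4k}),
\]
and so $W=4k+4-\frac{8k}{2k+1}r^{2k}+O(r^{4k})$. Thus $\La W<0$ for small $r$. At a first zero of $\La W$ we would have $\La^2W\ge0$, which we have excluded.
\end{proof}

\subsection{Local energy norms}
We divide the times near $T_-$ into \emph{blocks}
\[
J_j=[2^{-j-1},2^{-j}]\quad(k=1),\qquad J_j=[-j-1,-j]\quad(k=2),\qquad J_j=[-2^{j+1},-2^j]\quad(k=3).
\]
The index $j$ is always large, and implied constants do not depend on it. Let $\la(t)$ be a $C^1$ function that satisfies \eqref{rates} and is comparable on $J_j$ to $\la_j:=\max_{J_j}\la$. Set
\[
T_j=|J_j|,\qquad\tau_j=\max(1,T_j),\qquad\s_j=\la_j^{k/2},\qquad\e_j=\begin{cases}|\log\la_j|^{-1/2},&k=1,\\ \la_j^{1/2},&k=2,3.\end{cases}
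\]
We drop the index when working on one block $J$. By \eqref{rates},
\begin{equation}\label{num}
\begin{aligned}
&\tau=1,\quad\s\sim\e T,\quad\log(T/\la)\sim\e^{-2}\sim j&&\text{if }k=1,\\
&\tau=T,\quad T\s\sim\la,\quad T\e\lesssim1,\quad T\la\lesssim\e,\quad\textstyle\sum_j\e_j<\infty&&\text{if }k=2,3.
\end{aligned}
\end{equation}
The bound $T\e\lesssim1$ is where we use $k\le3$.

With time norms taken over $J$, define
\begin{gather*}
\|v\|_{LE}=\sup_{\rho>0}\rho^{-1/2}\|v\|_{L^2L^2(r<\rho)},\qquad\|v\|_{LE^*}=\sum_{\rho\in2^{\mathbb Z}}\rho^{1/2}\|v\|_{L^2L^2(\rho<r<2\rho)},\\
\|v\|_{LE^1}=\|\p_rv\|_{LE}+\|r^{-3/2}v\|_{L^2L^2}.
\end{gather*}
Note that $\|v/r\|_{LE}\le\|v\|_{LE^1}$. Solutions and sources are measured by
\begin{align*}
\|\vec h\|_S&=\|\vec h\|_{L^\infty\HH}+\tau^{-1/2}\big(\|h\|_{LE^1}+\|\dot h\|_{LE}\big),\\
\|\vec F\|_N&=\|F\|_{L^1H}+\inf_{\dot F=F_1+F_2}\big(\|F_1\|_{L^1L^2}+\tau^{1/2}\|F_2\|_{LE^*}\big).
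\end{align*}
We write $S_j,N_j$ for these norms on $J_j$, and abbreviate $\|h\|_S=\|(h,0)\|_S$ and $\|\dot F\|_N=\|(0,\dot F)\|_N$.

The bound \eqref{Rpt} is scale invariant. By Minkowski's inequality, its right side is bounded for the norms $\|r^{-\gamma}\cdot\|_{L^2}$ with $0<\gamma<2$. Taking $\gamma=1$ and $\gamma=3/2$, we see that
\begin{equation}\label{Sbdd}
\|Aw\|_S\lesssim\|w\|_S\quad\text{for every time-dependent operator $A$ obeying \eqref{Rpt} uniformly.}
\end{equation}

The part of $\vec h$ seen by the inner bubble is measured by
\[
[\vec h]=\|\om_\la h/r\|_{L^2}+\int_0^\infty\om_\la|\dot h|\,dr\lesssim\|\vec h\|_\HH .
\]

\begin{lem}\label{l:weights}
On each block, and for $a=a(t)$,
\begin{equation}\label{loc}
\big\|[\vec h]\big\|_{L^2(J)}\lesssim\e T^{1/2}\|\vec h\|_S,\qquad\|a\,\om_\la/r\|_N\lesssim\e T^{1/2}\|a\|_{L^2(J)} .
\end{equation}
If $k=1$ and $\om_\la$ is replaced by $\om_\la\mathbf 1_{r\le4T}$ or by $\om_\la^2$, both estimates hold with $\e^2$ in place of $\e$. Moreover,
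\begin{equation}\label{multi}
\begin{aligned}
\|r^{-2}(\phi_\la+\phi)vw\|_{L^1L^2}&\lesssim\tau\|v\|_S\|w\|_S,\\
\|r^{-2}v^2w\|_{L^1L^2}&\lesssim\tau\|v\|_{L^\infty H}\|v\|_S\|w\|_S,\\
\|r^{-2}\phi_\la\phi\,w\|_{L^1L^2}&\lesssim\e\|w\|_S .
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
On an annulus $r\sim\rho$ we have $\int|\dot h|\,dr\lesssim\|\dot h\|_{L^2}$ and $\|1/r\|_{L^2}\sim1$. If $k\ge2$, then \eqref{loc} follows from $\sum_\rho\rho^{1/2}\om(\rho/\la)\lesssim\la^{1/2}$. If $k=1$, we use the local energy norms on $r\le4T$, and $L^\infty\HH$ or $L^1L^2$ on $r\ge4T$. Then \eqref{loc} and its variants follow from
\[
\sum_{\rho\le4T}\rho^{1/2}\om(\rho/\la)\lesssim\e^2T^{1/2},\qquad\|\om_\la/r\|_{L^2(r\ge T)}\lesssim\e,\qquad\sup_{r\ge T}\om_\la\lesssim\e^2 .
\]

On an annulus $r\sim\rho$ we also have $\|v\|_{L^\infty}^2\lesssim\|v/r\|_{L^2}\|v\|_H$, with all norms restricted to the annulus. Hence
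\[
\|r^{-1/2}v\|_{L^2L^\infty(r\sim\rho)}\lesssim\|v\|_{LE^1},\qquad\|r^{-1/2}v^2\|_{L^2L^\infty}\lesssim\|v\|_{L^\infty H}\|v\|_{LE^1}.
\]
Multiplying by $r^{-3/2}w\in L^2L^2$ gives the first two lines of \eqref{multi}, since the dyadic suprema of $\phi_\la+\phi$ are summable. For the third, use $r^{-1/2}\phi_\la\phi\lesssim\la^{k-1/2}$ and $(T\tau)^{1/2}\la^{k-1/2}\lesssim\e$.
\end{proof}

\subsection{The linear estimate}
The transformed remainder will solve the system
\begin{equation}\label{lin}
\p_th=\dot h-\iota\ang{Z,\dot h}\phi+F,\qquad\p_t\dot h=-(L_0+r^{-2}W_\la+\iota V)h+\dot F .
\end{equation}

\begin{prop}\label{p:lin}
Let $\vec h\in C(J;\HH)$ solve \eqref{lin} with $\vec F\in L^1(J;\HH)$. Then
\begin{equation}\label{mor}
\|\vec h\|_S\lesssim\|\vec h\|_{L^\infty\HH}+\|\vec F\|_N .
\end{equation}
Suppose that $\vec h$ is such a solution on all blocks, with $\|\vec h\|_{L^\infty(J_i;\HH)}=O(\s_i)$, and that $\|\la'/\la\|_{L^2(J_i)}\lesssim T_i^{-1/2}$. Then
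\begin{equation}\label{sum}
\|\vec h\|_{S_j}\lesssim\sum_{i\ge j}\vartheta^{i-j}\|\vec F\|_{N_i},
\end{equation}
where $\vartheta=3/2$ if $k=1$ and $\vartheta=1$ if $k=2,3$. The constants do not depend on $\vec h$ or $\vec F$.
\end{prop}

\begin{proof}
The operator $L_0+W(0)r^{-2}$ is conjugate to $-\Delta$ on radial functions in dimension $2k+6$. On $J$, the remaining linear terms of \eqref{lin} are bounded operators on $\HH$. So $\vec h$ solves a free wave equation with a source in $L^1\HH$. Approximating its data and source by smooth functions justifies the identities below and shows that $\|\vec h\|_S<\infty$.

Let $a(r)=1+r/(r+\rho)$, $P=(k^2-\frac14+W_\la)r^{-2}$ and $\p=\p_r+\frac1{2r}$. If $\vec F=0$ and $\iota=0$, integration by parts in the variable $r^{1/2}h$ gives
\[
-2\frac d{dt}\ang{\dot h,a\,\p h}=\int_0^\infty\Big(a'\dot h^2+a'(\p h)^2-\p_r(aP)\,h^2\Big)r\,dr .
\]
Here $a'>0$, and $a'\ge1/(4\rho)$ on $r<\rho$. By Lemma \ref{l:W} and $ra'\le1/4$,
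\[
-\p_r(aP)\ge(2a/r-a')P\ge r^{-3}.
\]
In general, the terms containing $\iota$ add $O(\iota\|\vec h\|_\HH^2)$ to the identity. The source contributes $O(\|\vec F\|_N\|\vec h\|_S)$ after integration in time. Taking the supremum in $\rho$, we obtain
\[
\|h\|_{LE^1}^2+\|\dot h\|_{LE}^2\lesssim\tau\|\vec h\|_{L^\infty\HH}^2+\|\vec F\|_N\|\vec h\|_S ,
\]
and \eqref{mor} follows.

Next define $E(t)\ge0$ by
\[
E^2=\|\dot h\|_{L^2}^2+\ang{(L_0+r^{-2}W_\la+\iota V)h,h}+\iota\ang{Z,h}^2 .
\]
By \eqref{coer} and $W\ge0$ we have $E\sim\|\vec h\|_\HH$. Since $L\phi=0$ and $\ang{Z,\phi}=1$,
\[
\frac d{dt}E^2=-\frac{\la'}\la\ang{r^{-2}(\La W)_\la h,h}-2\iota\ang{Z,\dot h}\ang{r^{-2}W_\la\phi,h}+2\ang{\dot F,\dot h}+O(\|F\|_H\|h\|_H).
\]
The first term is $O(|\la'/\la|\,[\vec h]\,\|\vec h\|_\HH)$. The second is $O(\iota\la\|\vec h\|_\HH^2)$, because $W_\la\lesssim\la/r$ and $\phi/r^2\in L^2$ when $k\ge2$. By \eqref{loc} and \eqref{num}, both are $O(\e\|\vec h\|_S^2)$ in $L^1(J)$. Using \eqref{mor}, we conclude that
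\[
\sup_{J_j}E\le(1+C\e_j)\sup_{J_{j+1}}E+C\|\vec F\|_{N_j}.
\]
We iterate this inequality. By \eqref{num}, $\prod_{j\le l<i}(1+C\e_l)\lesssim\vartheta^{i-j}$ and $\vartheta^i\s_i\to0$. One more use of \eqref{mor} gives \eqref{sum}.
\end{proof}

\section{The modulation method in the transformed variables}

In this section and the next, $\vec\psi$ is a normalized two-bubble and $t$ is close to $T_-$. Constants may depend on $\vec\psi$.

\subsection{Modulation equations}
For $\Psi=Q_\la-Q_\mu$, with $\la$ small and $\mu$ near $1$, the interaction term is
\[
\Phi:=-r^{-2}\big(f(\Psi)-f(Q_\la)+f(Q_\mu)\big)=r^{-2}\big(\phi_\mu^2\sin2Q_\la-\phi_\la^2\sin2Q_\mu\big).
\]
It satisfies $\|r\Phi\|_{L^2}\lesssim\la^k$, as do $\la\p_\la\Phi$ and $\p_\mu\Phi$. Put $\nu=(\la/\mu)^k$ and $B(\nu)=8k-\pi^{-1}\E(\Psi,0)$. Then $B(0+)=0$ and $k\nu B'(\nu)=-2\ang{\Phi,\phi_\la}$. We have
\[
\sin2Q=4r^k+O(r^{2k}),\qquad\int_0^\infty\phi^3r^{k-1}dr=2k^2,\qquad\int_0^\infty\phi_\la^2\phi_\mu^2\,\frac{dr}r\lesssim\nu^2|\log\nu| .
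\]
It follows that
\begin{equation}\label{B}
B'(\nu)=16k+O(\nu|\log\nu|).
\end{equation}

\begin{lem}\label{l:mod}
There are $C^1$ functions $\la(t)$, satisfying \eqref{twob} and \eqref{rates}, and $\mu(t)\to1$, with $\mu\equiv1$ if $k=1$, such that $g=\psi-Q_\la+Q_\mu$ and $\dot g=\p_t\psi$ satisfy
\begin{equation}\label{orth}
\ang{Z_\ula,g}=0,\qquad\iota\ang{Z,g}=0,\qquad\|\vec g\|_\HH\lesssim\la^{k/2}.
\end{equation}
If $k=1$, then $\psi=\pi-Q$ for $r\ge t$.
\end{lem}

\begin{proof}
Near the parameters given by \eqref{twob}, the map $(\log\la,\mu)\mapsto(\la^{-1}\ang{Z_\ula,g},\ang{Z,g})$ has Jacobian matrix close to $\operatorname{diag}(1,-1)$. At those parameters its value is $o(1)$. The implicit function theorem gives $C^1$ parameters with the stated orthogonality and $\|\vec g\|_\HH\to0$. It changes $\la$ by a factor $1+o(1)$. For $k=1$ we use only the first variable and the first component.

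Let $k=1$ and $w=\psi-(\pi-Q)$. Since $\pi-Q$ is a static solution, $|\p_t^2w+L_0w|\lesssim|w|/r^2$. For $\rho>0$, the $\HH$ norm of $\vec w(t)$ on $r>\rho+t$ tends to $0$ as $t\to0$, by \eqref{twob}. The exterior energy inequality and Gronwall's lemma show that this norm vanishes. Hence $w=0$ for $r\ge t$. In particular $\ang{Z,g}=\ang{Z,\pi-Q_\la}=O(\la)$.

For every $k$, expanding $\E(\vec\psi)=8\pi k$ gives
\begin{equation}\label{en}
\|\dot g\|_{L^2}^2+\mathcal R=B(\nu)+2\ang{\Phi,g},\qquad\mathcal R:=\|\p_rg\|_{L^2}^2+2\int_0^1(1-x)\ang{r^{-2}f'(\Psi+xg)g,g}\,dx .
\end{equation}
Note that
\begin{equation}\label{fprime}
f'(\Psi)=k^2-2\phi_\la^2-2\phi_\mu^2+4\phi_\la\phi_\mu\cos\Psi .
\end{equation}
Take cutoffs with $\chi_1^2+\chi_2^2=1$ and $|\La\chi_i|\lesssim|\log\la|^{-1}$, where $\chi_1=1$ for $r\le\la^{2/3}$ and $\chi_2=1$ for $r\ge\la^{1/3}$. Then
\[
\mathcal R=\ang{(L_0+V^\la)\chi_1g,\chi_1g}+\ang{L\chi_2g,\chi_2g}+o(\|g\|_H^2).
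\]
By \eqref{coer} we get $\|g\|_H^2\le C\mathcal R+C\ang{Z,g}^2$. Now \eqref{en} and \eqref{B} give $\|\vec g\|_\HH^2\lesssim\la^k$.
\end{proof}

Our unknowns are $\la$, $\mu$ and
\[
\vec h=(U_\la g,U_\la\dot g),\qquad b=\begin{cases}0,&k=1,\\-\|\phi\|_{L^2}^{-2}\ang{\phi_\ula,\dot g},&k=2,3.\end{cases}
\]
They determine $\vec\psi$. Indeed, Lemma \ref{l:U} gives
\begin{equation}\label{inv}
g=h+R_\la h,\qquad\dot g=U_\la^*\dot h-b\phi_\ula .
\end{equation}
It also gives $\|g\|_H\sim\|h\|_H$ and $\|\vec h\|_\HH+|b|\lesssim\la^{k/2}$.

Equation \eqref{wm} reads
\begin{equation}\label{geq}
\p_tg=\dot g+\la'\phi_\ula-\mu'\phi_\umu,\qquad\p_t\dot g=-(L_0+V^\la+V^\mu)g+\Phi+\mathcal N,
\end{equation}
where, by \eqref{fprime},
\begin{equation}\label{NL}
-r^2\mathcal N=4\phi_\la\phi_\mu\,g\cos\Psi-k^2\sin2\Psi\sin^2g+\tfrac{k^2}2\cos2\Psi\,(\sin2g-2g).
\end{equation}
Differentiating the orthogonality conditions and using \eqref{inv}, we find
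\begin{equation}\label{modeq}
\begin{aligned}
\la'\big(1-\la^{-1}\ang{(\La_0Z)_\ula,g}\big)-\mu'\ang{Z_\ula,\phi_\umu}&=b+\ang{Y_\ula,\dot h},\\
\mu'\ang{Z,\phi_\umu}-(\la'-b)\ang{Z,\phi_\ula}&=\ang{Z-K_\la Z,\dot h}\qquad(k\ge2).
\end{aligned}
\end{equation}
The off-diagonal coefficients are $O(\la^{k+1})$ and $O(\la^{k-1})$. Hence $|\la'|+|\mu'|\lesssim\la^{k/2}$. In particular $\la\sim\la_j$ on $J_j$ also when $k=2$, so Section 2 applies to $\la$. Using \eqref{Ksmall}, we obtain on each block
\begin{equation}\label{modest}
\la'=b+\ang{Y_\ula,\dot h}+O(\s^2),\qquad\mu'=\iota\ang{Z,\dot h}+O\big((\la+|\mu-1|)\s\big).
\end{equation}

\subsection{The transformed system}
Apply $U_\la$ to \eqref{geq}. This annihilates the term $\la'\phi_\ula$. By Lemma \ref{l:W}, $\vec h$ solves \eqref{lin} with
\begin{equation}\label{F}
\vec F=(0,\la^{k-1}\mu^{-k}X_\ula)+\vec G,\qquad\vec G=\vec G_1+\dots+\vec G_5,
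\end{equation}
where
\begin{gather*}
\vec G_1=\frac{\la'}\la\big(U'_\la g,\ \Gamma_\la\dot h\big),\qquad\vec G_2=\Big(0,-\frac{\la'}\la b\,(U'\phi)_\ula\Big),\qquad\vec G_3=(0,U_\la\Phi^1),\qquad\vec G_4=(0,U_\la\mathcal N),\\
\vec G_5=\big(\iota\ang{Z,\dot h}\phi-\mu'U_\la\phi_\umu,\ \ \iota Vh-U_\la V^\mu g\big),\qquad\Phi^1:=\Phi+4\mu^{-k}r^{k-2}\phi_\la^2 .
\end{gather*}
On each block $\vec F\in L^1\HH$; for the cubic term this follows from $r^{-2}\psi^3\in L^1L^2$. By \eqref{loc}, Lemma \ref{l:U}(e) and \eqref{num},
\begin{equation}\label{X}
\|\la^{k-1}\mu^{-k}X_\ula\|_N\lesssim\e T\la^{k-1}\sim\e^\iota\s .
\end{equation}

Put $\bar\e=\e+T\sup_J|\mu-1|$. If $k=1$, then $\bar\e=\e$. If $k=3$, integrating $|\mu'|\lesssim|t|^{-3}$ gives $|\mu-1|\lesssim\la$, so $\bar\e\sim\e$. If $k=2$, we know for now only that $\bar\e_j\to0$.

\begin{prop}\label{p:apriori}
On each block,
\[
\|\vec h\|_S+\|g\|_S\lesssim\s,\qquad\|\la'/\la\|_{L^2(J)}\lesssim T^{-1/2},\qquad\|\vec G\|_N\lesssim\bar\e\s .
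\]
\end{prop}

\begin{proof}
Let $\Sigma=\s+\|\vec h\|_S$. By \eqref{inv} and \eqref{Sbdd}, $\|g\|_S\lesssim\Sigma$. If $k=1$, then \eqref{modest} and \eqref{loc} give $\|\la'\|_{L^2}\lesssim\e T^{1/2}\Sigma$. If $k\ge2$, then $\|\la'\|_{L^2}\lesssim T^{1/2}\s$. In both cases \eqref{num} yields
\[
\|\la'/\la\|_{L^2(J)}\lesssim T^{-1/2}\Sigma/\s .
\]
We estimate the five terms in turn.

(1) By \eqref{Gam}, $\|\vec G_1\|_\HH\lesssim|\la'/\la|\,[(g,\dot h)]$. So \eqref{loc} gives $\|\vec G_1\|_{L^1\HH}\lesssim\e\Sigma^2/\s$.

(2) By Lemma \ref{l:U}(e) and \eqref{loc}, $\|\vec G_2\|_N\lesssim\e\Sigma$.

(3) We have $|4r^k-\sin2Q|\lesssim r^k\min(r^{2k},1)$ and $r^k\phi_\la\lesssim1$. Therefore
\begin{equation}\label{Phi1}
|\Phi^1|\lesssim r^{-2}\phi_\la\min(r^{2k},1),
\end{equation}
and the same bound holds for $\la\p_\la\Phi^1$ and $\p_\mu\Phi^1$. Hence $\|\vec G_3\|_{L^1\HH}\lesssim T\la^k|\log\la|^{1/2}\lesssim\e\s$.

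(4) By \eqref{NL}, $r^2|\mathcal N|\lesssim\phi_\la\phi|g|+(\phi_\la+\phi)g^2+|g|^3$. Since $\tau\s\lesssim\e$, \eqref{multi} gives
\[
\|\vec G_4\|_{L^1\HH}\lesssim\e\Sigma+\tau\Sigma^2\lesssim\e\Sigma^2/\s .
\]

(5) If $k=1$, then $\vec G_5=(0,-U_\la Vg)$, so $\|\vec G_5\|_{L^1\HH}\lesssim T\s\lesssim\e\s$. If $k\ge2$, then
\begin{equation}\label{G5}
\vec G_5=\Big((\ang{Z,\dot h}-\mu')\phi+\mu'(\phi-\phi_\umu)+\mu'K_\la\phi_\umu,\ \ K_\la Vg-VK_\la g-U_\la(V^\mu-V)g\Big).
\end{equation}
By \eqref{modest} and \eqref{Ksmall}, $\|\vec G_5\|_\HH\lesssim(\la+|\mu-1|)\s$. Thus $\|\vec G_5\|_{L^1\HH}\lesssim\bar\e\s$.

Altogether $\|\vec G\|_N\lesssim\bar\e\Sigma^2/\s$. By \eqref{mor} and \eqref{X},
\[
\Sigma\le C\s+C\bar\e\Sigma^2/\s .
\]
Thus either $\Sigma\le2C\s$ or $\Sigma\ge\s/(2C\bar\e)$. The same alternative holds when the norms are restricted to a subinterval of $J$, with $T,\tau,\e,\s$ unchanged. Divide $J$ into finitely many intervals on each of which $\|\vec F\|_{L^1\HH}\le\s$, and join them one at a time. By \eqref{mor}, each step increases $\Sigma$ by $O(\s)$. For small $\bar\e$ the second alternative is therefore never reached. So $\Sigma\lesssim\s$, and all the claims follow.
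\end{proof}

\section{Asymptotics of two-bubble solutions}

We now gain a factor $\e$ over Proposition \ref{p:apriori}. In all three classes we will obtain
\begin{equation}\label{gain}
\|g\|_{L^\infty H}+\tau^{-1/2}\|r^{-3/2}h\|_{L^2L^2}\lesssim\e\s\qquad\text{on each block.}
\end{equation}

\subsection{The classes $k=2,3$}
Let $\kappa=4\sqrt k/\|\phi\|_{L^2}$. By Lemma \ref{l:U}(a), the identity \eqref{en} becomes
\begin{equation}\label{enb}
\|\phi\|_{L^2}^2\frac{b^2}{\la^k}=\mu^{-k}\frac{B(\nu)}\nu+\la^{-k}\big(2\ang{\Phi,g}-\mathcal R-\|\dot h\|_{L^2}^2\big).
\end{equation}

\begin{prop}\label{p:k23}
Let $k\in\{2,3\}$. Then $\|\vec h\|_S\lesssim\e\s$ on each block, so \eqref{gain} holds. Moreover
\[
|\mu-1|\lesssim\la,\qquad b=\kappa\la^{k/2}(1+O(\la)),\qquad\la'=\kappa\la^{k/2}(1+O(\la^{1/2})).
\]
Consequently $e^{-\kappa t}\la(t)$ has a positive limit as $t\to-\infty$ if $k=2$, and $t^2\la(t)\to4/\kappa^2$ if $k=3$.
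\end{prop}

\begin{proof}
By \eqref{sum}, \eqref{X} and Proposition \ref{p:apriori},
\begin{equation}\label{sum23}
\|\vec h\|_{S_j}\lesssim\sum_{i\ge j}\bar\e_i\s_i .
\end{equation}
We claim that $\la_i\lesssim e^{-\gamma(i-j)}\la_j$ for $i\ge j$ and some $\gamma>0$. For $k=3$ this follows from \eqref{rates}.

For $k=2$, choose $0<\gamma<\kappa$ such that $e^{-\gamma t}\la(t)\to0$ as $t\to-\infty$. Call $t$ a record time if $e^{-\gamma t'}\la(t')\le e^{-\gamma t}\la(t)$ for all $t'\le t$. Record times form a closed set that is unbounded below. At a record time $t\in J_j$ we have $\sum_{i\ge j}\s_i\lesssim\la(t)$, so \eqref{sum23} gives $\|\vec h(t)\|_\HH=o(\la(t))$. Then \eqref{enb} and \eqref{modest} give $|\la'|=(\kappa+o(1))\la$. Also $\la'\ge\gamma\la$ at a record time. So $\la'>\gamma\la$ at every sufficiently negative record time, and all slightly later times are record times too. Hence all sufficiently negative times are record times, which proves the claim.

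Integrating $|\mu'|\lesssim\s$ now gives $|\mu-1|\lesssim\la$, so $\bar\e\sim\e$. Then \eqref{sum23} gives $\|\vec h\|_S\lesssim\e\s$. By \eqref{enb} and \eqref{modest}, we have $|b|=\kappa\la^{k/2}(1+O(\la))$ and $\la'=b+O(\e\s)$. The continuous function $b$ thus has constant sign. The sign is positive, because $\la\to0$ as $t\to-\infty$. The last assertions follow by integration.
\end{proof}

\subsection{The corotational class}
For $k=1$, the gain comes from restricting to the light cone. Let $\chi_t(r)=\chi(r/t)$, where $\chi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$.

\begin{prop}\label{p:k1}
Let $k=1$. Then $\|\chi_t\vec h\|_S\lesssim\e\s$ on each block, and \eqref{gain} holds.
\end{prop}

\begin{proof}
For $r>t$ we have $g=\pi-Q_\la$ and $\dot g=0$. By \eqref{Kpt},
\begin{equation}\label{ext}
\|h\|_{H(r>t)}\lesssim\la/t+\e^2\|g\|_H\lesssim\e\s .
\end{equation}
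Put $\beta=-\ang{\phi_\ula,\dot g}/I(t/\la)$. Since $I(t/\la)\sim\e^{-2}$, the Cauchy--Schwarz inequality gives $|\beta|\lesssim\e\s$. For $r>t$,
\begin{equation}\label{ext2}
\dot h=-K_\la\dot g=\beta\,I(t/\la)\,z_\la/r=O(\e\s/r).
\end{equation}
The pair $\chi_t\vec h$ solves \eqref{lin} with source
\[
\chi_t\vec F+\big((\p_t\chi_t)h,\ (\p_t\chi_t)\dot h+[L_0,\chi_t]h\big).
\]
The second term is supported in $t\le r\le2t$. By \eqref{ext} and \eqref{ext2}, its $\HH$ norm is $O(\e\s/t)$. Proposition \ref{p:apriori} gives $\|\chi_t\vec G\|_N\lesssim\e\s$. The improved form of \eqref{loc} gives $\|\chi_tX_\ula\|_N\lesssim\e^2T\sim\e\s$. Since $\e_i\s_i\sim2^{-i}/i$, \eqref{sum} yields $\|\chi_t\vec h\|_S\lesssim\e\s$. Together with \eqref{ext}, this implies \eqref{gain}.
\end{proof}

\subsection{Proof of Theorem \ref{t:rate}}
The statement for $r\ge t$ is in Lemma \ref{l:mod}. The bound $\|g\|_H\lesssim t/|\log t|$ is in \eqref{gain}. Then \eqref{en} and \eqref{B} give $\|\dot g\|_{L^2}^2=16\la(1+O(\e^2))$. It remains to compute $\la$.

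By \eqref{planch} on $r<t$ and Proposition \ref{p:k1},
\[
I(t/\la)\beta^2=\|\dot g\|_{L^2}^2-\|\dot h\|^2_{L^2(r<t)}=16\la(1+O(\e^2)).
\]
Let $\ell(t)=|\log t|+\log|\log t|$. By \eqref{rates}, $I(t/\la)=4\ell+O(1)$. Hence
\[
|\beta|=2(\la/\ell)^{1/2}\big(1+O(\ell^{-1})\big).
\]
In particular the continuous function $\beta$ has constant sign.

For $r>t$ we have $Y_\ula=z_\la/r$. Also $z^2=-\La(1/I)$. So \eqref{ext2} gives $\int_t^\infty Y_\ula\dot h\,r\,dr=\beta$. On $r<t$ we apply the improved form of \eqref{loc} to $\chi_t\vec h$. With \eqref{modest}, this gives
\[
\|\la'-\beta\|_{L^1(J)}\lesssim\e^2T\|\chi_t\vec h\|_S+T\s^2\lesssim\e^2\s^2 .
\]
Divide by $2\sqrt\la$ and sum over the blocks, to obtain
\[
\sqrt{\la(t)}=\pm\int_0^t\ell(t')^{-1/2}dt'+O(t\ell^{-3/2})=\pm t\ell^{-1/2}\big(1+O(\ell^{-1})\big).
\]
The sign must be positive, and $\la=t^2/(\ell+O(1))$. \qed

\section{Uniqueness of non-scattering threshold solutions}

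Let $\psi$ and $\ti\psi$ be normalized two-bubbles. A tilde marks the objects attached to $\ti\psi$, and $\de A=\ti A-A$ for any such object $A$. The numbers $\s_j,\e_j$ are those of $\psi$. Fix a large $j_0$ and put $t_0=\max J_{j_0}$. No constant below depends on $j_0$.

If $k=1$, then $\ti\la\sim\la$ by \eqref{rates}. If $k=2,3$, we translate $\ti\psi$ in time, in two steps. By Proposition \ref{p:k23} we can first arrange, independently of $j_0$, that $\ti\la/\la\to1$ as $t\to-\infty$. By the same proposition, a further translation of size $o(T_{j_0})$ achieves
\begin{equation}\label{match}
\ti\la(t_0)=\la(t_0)\qquad(k=2,3).
\end{equation}
This second translation moves each $J_j$ with $j\ge j_0$ into $J_{j-1}\cup J_j\cup J_{j+1}$. So $\ti\la\sim\la$ for $t\le t_0$, and the estimates of Sections 3 and 4 hold for $\ti\psi$ with uniform constants.

Define
\[
D_1=\sup_{j\ge j_0}\s_j^{-1}\|\de\vec h\|_{S_j},\qquad D_2=\sup_{t\le t_0}\big(|\de\log\la|+|\de\mu|+\la^{-k/2}|\de b|\big),\qquad D=D_1+D_2 .
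\]
By Proposition \ref{p:apriori}, $D<\infty$. We will show that $D\lesssim\e_{j_0}D$.

\subsection{Estimates for differences}

\begin{lem}\label{l:diff}
On each block $J_j$ with $j\ge j_0$,
\begin{gather}
\|\de g\|_S\lesssim\s D,\qquad|\de\mu|\lesssim\la D,\qquad\|\de\vec G\|_N\lesssim\e\s D,\label{d1}\\
\|\de\la'-\de b\|_{L^2(J)}\lesssim\e T^{1/2}\s\,\big(D_1+(\iota+\e)D\big).\label{d2}
\end{gather}
\end{lem}

\begin{proof}
We write the difference of any coefficient as an integral of its derivatives in $\log\la$ and $\mu$. All intermediate scales are comparable to $\la$.

We have
\[
U_\la\de g=\de h-(\de U_\la)\ti g,\qquad\ang{Z_\ula,\de g}=-\ang{\de Z_\ula,\ti g}.
\]
The operators $\de U_\la$ and $v\mapsto\ang{\de Z_\ula,v}\phi_\ula$ obey \eqref{Rpt} with constant $O(D)$. So Lemma \ref{l:U}(c) and \eqref{Sbdd} give $\|\de g\|_S\lesssim\s D$.

Subtract the two copies of \eqref{modeq}. The four coefficients on the left have differences $O(\s D)$, $O(\la^{k+1}D)$, $O(|\de\mu|)$ and $O(\la^{k-1}D)$, in the order in which they appear. For $k\ge2$ we also have $\|\de K_\la Z\|_{L^2}\lesssim\la D$, by \eqref{Ksmall}. It follows first that $|\de\la'|+|\de\mu'|\lesssim\s D$. Integrating from $T_-$ gives $|\de\mu|\lesssim\la D$. Returning to \eqref{modeq}, we get
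\begin{equation}\label{dmod}
\de\la'=\de b+\de\ang{Y_\ula,\dot h}+O(\s^2D),\qquad\de\big(\mu'-\iota\ang{Z,\dot h}\big)=O(\la\s D).
\end{equation}
By Lemma \ref{l:U}(e), $|\de Y_\ula|\lesssim D\om_\la/r$, and $|\de Y_\ula|\lesssim D\om_\la^2/r$ if $k=1$. Lemma \ref{l:weights} now gives \eqref{d2}. With \eqref{num}, we deduce
\[
\|\de(\la'/\la)\|_{L^2(J)}\lesssim T^{-1/2}D .
\]

We turn to $\de\vec G$, following the proof of Proposition \ref{p:apriori}.

(1) By \eqref{Gam}, including its bounds for $U''$ and $\Gamma'$,
\[
\|\de\vec G_1\|_\HH\lesssim\big(|\de(\la'/\la)|+D|\ti\la'/\ti\la|\big)\,[(g,\dot h)]+|\ti\la'/\ti\la|\,[(\de g,\de\dot h)].
\]
By \eqref{loc}, this is $O(\e\s D)$ in $L^1(J)$.

(2) The second component of $\de\vec G_2$ is bounded by $C\s\big(|\de(\la'/\la)|+D|\la'/\la|\big)\om_\la/r$. By \eqref{loc}, its $N$ norm is $O(\e\s D)$.

(3) We have $\|\de U_\la\|_{L^2\to L^2}\lesssim D$, since the kernel of $U'$ is $O(\om(r)\om(s))$. Also $\de\Phi^1$ obeys \eqref{Phi1} with an extra factor $D$. Hence $\|\de\vec G_3\|_{L^1\HH}\lesssim\e\s D$.

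(4) With $\bar g=|g|+|\ti g|$, formula \eqref{NL} gives
\[
r^2|\de\mathcal N|\lesssim\big(\phi_\la\phi+(\phi_\la+\phi)\bar g+\bar g^2\big)\big(|\de g|+D\bar g\big).
\]
By \eqref{multi}, $\|\de\vec G_4\|_{L^1\HH}\lesssim(\e+\tau\s)\s D\lesssim\e\s D$.

(5) If $k=1$, then $\|\de\vec G_5\|_\HH\lesssim\s D$. If $k\ge2$, each term of \eqref{G5} has difference $O(\la\s D)$ in $\HH$. This follows from \eqref{dmod}, from \eqref{Ksmall} for $K$ and $U'$, and from the bounds $|\mu-1|\lesssim\la$ and $|\de\mu|\lesssim\la D$. In both cases $\|\de\vec G_5\|_{L^1\HH}\lesssim\e\s D$.
\end{proof}

\begin{lem}\label{l:D1}
We have $D_1\lesssim\e_{j_0}D+\iota D_2$.
\end{lem}

\begin{proof}
The pair $\de\vec h$ solves \eqref{lin}, with scale $\la$ and source
\[
\de\vec G+\big(0,\ \de(\la^{k-1}\mu^{-k}X_\ula)-r^{-2}(\de W_\la)\ti h\big).
\]
If $k\ge2$, the proof of \eqref{X} gives $\|\de(\la^{k-1}\mu^{-k}X_\ula)\|_N\lesssim\e\s D$. If $k=1$, this term is $\de X_\ula=O(D\om_\la^2/r)$. By Lemma \ref{l:weights}, its $N$ norm is $O(\e^2TD)=O(\e\s D)$.

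Next, $|\de W_\la|\lesssim D_2\,\om_\la^2$ and $\sum_{\rho\in2^{\mathbb Z}}\om(\rho/\la)^2\lesssim1$. So \eqref{gain} gives
\[
\tau^{1/2}\|r^{-2}(\de W_\la)\ti h\|_{LE^*}\lesssim\tau^{1/2}D_2\|r^{-3/2}\ti h\|_{L^2L^2}\lesssim\tau\e\s D_2 .
\]
By \eqref{num}, $\tau\e\lesssim\e+\iota$. With \eqref{d1}, the whole source is therefore $O(\s_i(\e_{j_0}D+\iota D_2))$ in $N_i$, for $i\ge j_0$. Since $\sum_{i\ge j}\vartheta^{i-j}\s_i\lesssim\s_j$, the lemma follows from \eqref{sum}.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
First let $k=1$, so that $D_2=\sup|\de\log\la|$. By \eqref{d2} and $\e T\s\sim\la$,
\[
\|\de\la'\|_{L^1(J_i)}\lesssim\la_i(D_1+\e_{j_0}D),\qquad i\ge j_0 .
\]
Both scales vanish at $t=0$. Summing over $i\ge j$ gives $|\de\la|\lesssim\la_j(D_1+\e_{j_0}D)$ on $J_j$. Thus $D_2\lesssim D_1+\e_{j_0}D$. Since $\iota=0$, Lemma \ref{l:D1} yields $D\lesssim\e_{j_0}D$.

Now let $k\in\{2,3\}$, and subtract the two copies of \eqref{enb}. By \eqref{B}, $\nu\p_\nu(B(\nu)/\nu)=O(\nu|\log\nu|)$. With $|\de\mu|\lesssim\la D$, the first term on the right of \eqref{enb} has difference $O(\la D)$. By Proposition \ref{p:k23}, both solutions satisfy $\|g\|_H+\|\dot h\|_{L^2}\lesssim\e\s$. So \eqref{d1} and $\|\de\Psi\|_{L^\infty}\lesssim D$ give
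\[
|\de\ang{\Phi,g}|+|\de\mathcal R|+\big|\de\|\dot h\|_{L^2}^2\big|\lesssim\e\s^2D .
\]
The difference of the factor $\la^{-k}$ contributes $O(\e^2D)$. Both values of $\la^{-k/2}b$ are close to $\kappa>0$, and so
\begin{equation}\label{db}
|\de(\la^{-k/2}b)|\lesssim\e D .
\end{equation}

Let $\Theta$ be a primitive of $x\mapsto x^{-k/2}$. Then
\[
\frac d{dt}\Theta(\la)=\la^{-k/2}b+\la^{-k/2}(\la'-b).
\]
By \eqref{db}, \eqref{d2} and $|\la'-b|\lesssim\e\s$, we have $\|\frac d{dt}\de\Theta(\la)\|_{L^1(J_i)}\lesssim\e_iT_iD$. On $J_j$ we also have $|\de\Theta(\la)|\sim T_j|\de\log\la|$. Integrating backward from $t_0$ and using \eqref{match}, we find on $J_j$
\[
|\de\log\la|\lesssim T_j^{-1}\sum_{i=j_0}^j\e_iT_iD\le\sum_{i\ge j_0}\e_iD\lesssim\e_{j_0}D .
\]
Together with \eqref{db} and $|\de\mu|\lesssim\la D$, this gives $D_2\lesssim\e_{j_0}D$. Lemma \ref{l:D1} again yields $D\lesssim\e_{j_0}D$.

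In every case $D$ is finite, and $\e_{j_0}\to0$ as $j_0\to\infty$. Hence $D=0$ for large $j_0$. By \eqref{inv}, the two solutions have the same data at $t_0$, so they coincide. \qed

\end{document}
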